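\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\mathbf s}\newcommand{\bt}{\mathbf t}\newcommand{\bg}{\mathbf g}
\newcommand{\tl}{\triangleleft}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}

\title{The groups of near-group categories of type $G+|G|$}
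\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A near-group category of type $G+|G|$ is a fusion category whose simple objects are a finite group $G$ and one further object $\rho$, which occurs $|G|$ times in its own square. We prove that such a category exists if and only if $G$ is abelian and can be generated by two elements. Existence is due to Radchenko and Wheeler. For the converse we build from any such category a categorification of the Hecke algebra of $S_p$, and count objects in its center.
\end{abstract}

\maketitle

\section{Results}

A near-group category has a finite group $G$ of invertible objects and one other simple object $\rho$. Its fusion rules are
\[
g\rho=\rho g=\rho,\qquad \rho\rho=\bigoplus_{g\in G}g\ \oplus\ m\rho ,
\]
and it is said to have type $G+m$. We work over $\C$ until section 6, and ask which groups occur.

For $m=0$ the answer is all abelian groups \cite{TY}; Siehler \cite{Si} showed that only the elementary abelian 2-groups remain if a braiding is required. For $m\ge|G|$ the dimension of $\rho$ is irrational, $G$ is abelian, and $|G|$ divides $m$ \cite{NO}. The basic irrational case is $m=|G|$. Izumi \cite{I1,I2} described the unitary categories of this type by polynomial equations. Evans and Gannon \cite{EG} studied the solutions for $|G|\le13$ and conjectured that every cyclic group occurs. Schopieray \cite{Sc} excluded $(\Z/2)^r$ for $r\ge3$, and \cite{SWY} treats further families of groups of square order. Recently Radchenko and Wheeler \cite{RW} used special values of the modular quantum dilogarithm to prove:

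\begin{theorem}[Radchenko--Wheeler]\label{RW}
If $G$ is a product of two finite cyclic groups, there is a fusion category of type $G+|G|$.
\end{theorem}

Their groups are quotients of lattices in real quadratic fields, so the restriction to two generators comes with the construction. Our main result is that no other group is possible. Unitarity is not assumed.

\begin{theorem}\label{main}
Let $G$ be a finite group. A fusion category of type $G+|G|$ exists if and only if $G$ is abelian and can be generated by two elements.
\end{theorem}

\begin{corollary}\leavevmode
\begin{enumerate}
\item If $A$ is a nontrivial finite abelian group, a category of type $A^r+|A^r|$ does not exist for any $r\ge3$.
\item A finite abelian group that needs three or more generators carries no finite quantum dilogarithm in the sense of \cite{RW}, and no solution of Izumi's equations for $m=|G|$.
\end{enumerate}
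\end{corollary}

Part (1) is the case $m=|G|$ of a conjecture in the introduction of \cite{Sc}, with a bound independent of $A$. Part (2) follows because each such function produces a category of type $G+|G|$ \cite{I1,RW}. Section 5 illustrates the obstruction, and section 6 discusses the ground field.

\subsection{Remarks}
\begin{enumerate}
\item We show that the $p$-torsion subgroup $G[p]$ has order at most $p^2$ for each prime $p$. The guide is an analogy in which a near-group category corresponds to $GL_2$ over a finite field, with $G$ in place of the multiplicative group. In section 3 we construct the category that corresponds to $GL_p$. In section 4 we count the objects of its center that are fixed by tensoring with an invertible object of order $p$. The principal series supplies many of them, and a trace computation leaves room for them only if $|G[p]|\le p^2$.
\item The construction borrows several ideas. The use of commuting left and right operators is the classical way to construct Hecke algebras, and the condition we verify is a form of Ocneanu's flatness. For trivial $G$ and $p=3$, a category with these fusion rules appears in \cite{IMP,L}. The picture of trivalent vertices as branch points of a cover comes from spectral networks and weaves \cite{FN,CZ}.
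\item We prove nothing about $m=k|G|$ with $k\ge2$. There the object $v$ of \ref{extract} is not simple, and the proof of Lemma \ref{three} does not apply.
\end{enumerate}

\section{The invariants}

\subsection{Notation}\label{notation}
From now on $\cC$ has type $G+n$, where $n=|G|$. By \cite[Theorem A.6]{NO}, $G$ is abelian; we write it additively. By \cite{Th}, $\cC$ is spherical. The invertible objects have dimension 1, and $d=\dim\rho$ is irrational and satisfies $d^2=n+nd$. Products of objects are written by juxtaposition.

For a fusion category $\cX$, let $I\colon\cX\to\cZ(\cX)$ be the adjoint of the forgetful functor from the center. We use the standard tube algebra formula \cite{ENO1,M1}
\begin{equation}\label{tube}
\Hom(I(X),I(X'))=\bigoplus_{Y\text{ simple}}\Hom(XY,YX').
\end{equation}

Suppose that a pointed braided subcategory of $\cX$ lifts to $\cZ(\cX)$, with half-braidings $c_{\xi,Y}\colon\xi Y\to Y\xi$. Let $Y$ be simple, let $H$ be its stabilizer in the pointed subcategory, and choose isomorphisms $l_\xi\colon\xi Y\to Y$ for $\xi\in H$. The equation
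\begin{equation}\label{Xi}
l_\nu(1\otimes l_\xi)(c_{\xi,\nu}\otimes1)=\Xi_Y(\xi,\nu)\,l_\xi(1\otimes l_\nu)
\end{equation}
defines a bicharacter $\Xi_Y$ of $H$, the Kreuzer--Schellekens bicharacter. The pair $(H,\Xi_Y)$ determines, up to equivalence, the module category that $Y$ generates over the pointed subcategory; see \cite{DN}.

\begin{lemma}\label{bichar}
Each $g\in G$ has a unique half-braiding in $\cC$. The resulting bicharacter $\ip gh=\Xi_\rho(g,h)$ is symmetric and nondegenerate.
\end{lemma}

\begin{proof}
This is known for unitary categories \cite{I2}; we give a proof in general. By \eqref{tube}, the semisimple algebra $\End(I(g))$ has dimension $n+1$. The invertible objects have trivial associator, since they fix $\rho$, so the terms with $Y$ invertible form a subalgebra $\C[G]$. Hence $\End(I(g))$ is commutative. The categorical trace vanishes on the terms with $Y\ne\one$, so $\C[G]$ cuts $I(g)$ into $n$ pieces of dimension $\dim\cC/n=2+d$. As an object of $\cC$, each piece is the sum of $\rho$ and two invertibles. One piece must split into two simple objects of $\cZ(\cC)$. Both contain $g$, so one of them is $g$ itself. The half-braiding is unique because $\cC$ has no nontrivial grading.

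Put $r_h=l_hc_{h,\rho}^{-1}\colon\rho h\to\rho$. Then \eqref{Xi} becomes
\[
l_g(1\otimes r_h)=\ip hg\,r_h(l_g\otimes1).
\]
Duality exchanges left and right and fixes $\rho$. Applying it to this equation gives $\ip hg=\ip{-g}{-h}$, which is symmetry.

Rescale the automorphisms $U(h)=(r_h\otimes1)(1\otimes l_h^{-1})$ of $\rho\rho$ so that they fix the summand $\one$. They form a representation of $G$, and $U(h)$ acts on the summand $g$ by $\ip hg^{-1}$. For $h\neq0$ the trace of $U(h)$ is zero, because closing one strand gives a morphism between $\one$ and $h$. The invariant part of $\rho\rho$ therefore has dimension $d^2/n=1+d$, and contains only one invertible object. This is nondegeneracy.
\end{proof}

\subsection{Twisted sectors}
Choose a quadratic form $q\colon G\to\C^\times$ with $q(-g)=q(g)$ and $q(g+h)=q(g)q(h)\ip gh$. Let $\cA$ be the corresponding pointed modular category. Fix an integer $p\ge2$ and put
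\[
W=S_p,\qquad N=G^p,\qquad \ip\xi\nu=\prod_j\ip{\xi_j}{\nu_j}.
\]
The simple reflections of $W$ are $s_i$ and the simple roots are $\alpha_i=e_i-e_{i+1}$. For a root $\alpha=e_i-e_j$, let $\alpha(g)\in N$ have $g$ in position $i$, $-g$ in position $j$, and zeros elsewhere. Put $\bg=(g,\dots,g)$.

A strict $W$-crossed braided category is a graded strict monoidal category $\cG=\bigoplus_w\cG_w$ with a strict action of $W$, such that ${}^w\cG_x=\cG_{wxw^{-1}}$, and with natural isomorphisms
\[
c_{X,Y}\colon XY\to{}^wY\,X\qquad(X\in\cG_w).
\]
These commute with the action of $W$ and satisfy the two hexagon equations; that is, they are multiplicative in each variable.

\begin{lemma}\label{nets}
For each $p$ there is a strict $W$-crossed braided unitary fusion category $\cG$ with the following properties. We write $\cE=\cE_1\oplus\cE_s$ for the case $p=2$.
\begin{enumerate}
\item Every $\cG_w$ is nonzero, $\cG_1=\cA^{\boxtimes p}$, and $W$ permutes the coordinates of $N$. Each $\bg$ is represented by an object fixed by $W$.
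\item $\cG_1\oplus\cG_{s_1}=\cE\boxtimes\cA^{\boxtimes(p-2)}$, compatibly with $c$ and the action of $s_1$. Permutations fixing $1$ and $2$ fix all objects and morphisms of $\cE$.
\item Objects in the translates of $\cE$ belonging to two disjoint transpositions commute, and their crossed braiding is the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Every nondegenerate finite quadratic form is the discriminant form of a positive definite even lattice \cite{N}. Hence $\cA$ is the representation category of a completely rational conformal net \cite{DX,B}. Let $\cG$ be M\"uger's category of $W$-twisted localized endomorphisms of finite dimension of the $p$-th tensor power of this net. By \cite{M2} it is a strict crossed braided category, every component is nonzero, and the trivial component is the representation category.

The group acts by conjugation with permutations of the tensor factors, so it fixes the $p$-th tensor power of an endomorphism. Embed $\cE$ by tensoring its endomorphisms and intertwiners with the identity of the other factors. This gives (2), the equality following from a dimension count. In (3) the endomorphisms and their charge transporters act on different tensor factors.
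\end{proof}

Nets play no further role. If $Y\in\cG_w$ is simple, its stabilizer in $N$ and its bicharacter are
\begin{equation}\label{stab}
H_w=(1-w)N,\qquad \Xi_w(\nu,\xi-w\xi)=\ip\nu\xi\qquad(\nu\in H_w,\ \xi\in N).
\end{equation}
Indeed, $c_{Y,\xi}c_{\xi,Y}$ is an isomorphism $\xi Y\to{}^w\xi\,Y$, and its naturality with respect to $l_\nu$ gives the second formula. Taking $\xi$ fixed by $w$ shows that the stabilizer lies in $(N^w)^\perp=(1-w)N$. Note that $\Xi_w$ is nondegenerate.

\subsection{Extracting the associativity}\label{extract}
We now describe $\cC$ by data in $\cE$. A bar denotes the action of $s$.

Since $q(g)q(-g)=\ip gg$, the assignment $g\mapsto(g,-g)$ embeds the pointed subcategory of $\cZ(\cC)$ from Lemma \ref{bichar} in $\cE_1$, as a braided category. Let $\cC'$ be the relative tensor product of $\cE_1$ and $\cC$ over this subcategory. It is the de-equivariantization of $\cE_1\boxtimes\cC$ that identifies $(g,-g)$ with $g$, where $(g,-g)$ is made central by the reverse braiding. This is a fusion category, and its subcategory $\cE_1$ lifts to its center.

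As an $\cE_1$-module category, $\cC'$ is the sum of $\cE_1$ and the module generated by $\rho$. By \eqref{stab} and \ref{notation}, the latter is equivalent to $\cE_s$. So we may identify $\cC'$ with $\cE$ as a module category, and only the product $*$ of two objects of $\cE_s$ remains to be described. By \cite{ENO2}, multiplication gives $\cE_s\boxtimes_{\cE_1}\cE_s\simeq\cE_1$. Module functors between components of $\cE$ are multiplications by objects of $\cE$, and their natural transformations come from morphisms of these objects. Therefore
\[
X*Y=jXY\oplus vXY\qquad(X,Y\in\cE_s)
\]
for some $j\in\cE_1$ and $v\in\cE_s$. For simple $X$ and $Y$, the object $XY$ has $n$ simple summands, and so does each of the two parts of $\rho*\rho$. Hence $j$ and $v$ are simple.

The associator consists of isomorphisms $jv\to j\bar v$ and $j\oplus vv\to\bar j\oplus v\bar v$. So $j\cong\bar j$, which means that $j=\xi\bar\xi$ for some $\xi=(g,0)$. Changing the identification with $\cE_s$ by $\xi^{\pm1}$ makes $j=\one$. The associator is now a pair of isomorphisms
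\[
\omega\colon v\to\bar v,\qquad
F=\begin{pmatrix}F_{00}&F_{01}\\F_{10}&F_{11}\end{pmatrix}\colon\one\oplus vv\to\one\oplus v\bar v .
\]

It is convenient to use matrices of objects. Put
\[
L=\begin{pmatrix}0&\one\\ \one&v\end{pmatrix},\qquad D=\diag(v,\bar v),\qquad
\Phi=\begin{pmatrix}1&\omega\\1&F\end{pmatrix}\colon L^2\to L\bar L ,
\]
where $\Phi$ acts entry by entry. Note that $L^2=1\oplus Lv$ and $L\bar L=1\oplus LD$. If we write an object of $\cC'$ as a column $X$, then $Y*X=LYX$ and $X*Y=LXY$ for $Y\in\cE_s$. The pentagon axiom takes either of the forms
\begin{equation}\label{pent}
(L\bar\Phi)(\Phi\bar L)(L\Phi)
=\bigl(1\oplus(\Phi\bar D)(Lc^{-1})\bigr)(\Phi L)
=(\Phi L)\bigl(1\oplus(Lc^{-1})(\Phi v)\bigr).
\end{equation}
Here $c$ is the crossed braiding $L\bar D\to DL$ in the middle and $vL\to\bar Lv$ on the right.

The upper right entry of \eqref{pent} is
\begin{equation}\label{P1}
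\bar F\,(1\oplus(\omega\otimes1))\,F=1\oplus(\omega\otimes1)c_{v,v}^{-1}(\omega\otimes1).
\end{equation}
Three components of the lower right entry are
\begin{gather}
\bar\omega(F_{01}\otimes1)(1\otimes F_{10})=F_{00}=(1\otimes\bar F_{01})(F_{10}\otimes1)\omega,\label{P2}\\
(F_{01}\otimes1)(1\otimes c_{v,v}^{-1})(F_{10}\otimes1)=F_{00}\,\bar\omega\omega.\label{P3}
\end{gather}
To simplify these, define a scalar $\tau$, an automorphism $\beta$ of $vv$, and automorphisms $E,P$ of $\one\oplus vv$ by
\[
\tau=\bar\omega\omega,\qquad\beta=(\omega^{-1}\otimes1)c_{v,v},\qquad
E=(1\oplus(1\otimes\omega^{-1}))F,\qquad P=\tau\oplus1 .
\]

\begin{lemma}\label{two}
We have $vv\cong\bigoplus_g(g,-g)$. Let $\eta\colon\one\to vv$ be nonzero, and let $E^\vee$ be obtained from $E$ by exchanging its values on the summands $(g,-g)$ and $(-g,g)$ for all $g\ne0$. Then
\[
(\omega\otimes\omega)\eta=\tau\bar\eta,\qquad\beta\eta=\tau\eta,\qquad
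EP^{-1}E^\vee=\tau^{-1}(1\oplus\beta^{-1}).
\]
\end{lemma}

\begin{proof}
If $F_{00}=0$, then $F_{01}$ and $F_{10}$ are nonzero since $F$ is invertible. The zigzag in \eqref{P2} is then nonzero, which is absurd. So $F_{00}\neq0$, and \eqref{P2} shows that $v$ is self-dual. With \eqref{stab} this gives the decomposition of $vv$.

Put $\epsilon=F_{01}$ and $\eta=F_{00}^{-1}(1\otimes\bar\omega)F_{10}$. The first equation of \eqref{P2} says that $(\epsilon\otimes1)(1\otimes\eta)=1$, and so also $(1\otimes\epsilon)(\eta\otimes1)=1$. The second then says that $\bar\epsilon(\omega\otimes\omega)=\tau\epsilon$. Since $\bar\epsilon\bar\eta=\epsilon\eta\ne0$, the first formula follows.

Naturality of $c_{v,-}$ with respect to $\eta$ now reads $(1\otimes\beta)(\beta\otimes1)(1\otimes\eta)=\tau^{-1}\eta\otimes1$. If $\beta\eta=\beta_0\eta$, it follows that $(\epsilon\otimes1)(1\otimes\beta^{-1})(\eta\otimes1)=\tau\beta_0$. By \eqref{P3} the left side is $\tau^2$. So $\beta_0=\tau$.

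Let $\Omega=1\oplus(\omega\otimes\omega)$. The action of $s$ exchanges $(g,-g)$ and $(-g,g)$, so the formulas for $\bar\epsilon$ and $\bar\eta$ give $\Omega^{-1}\bar E\Omega=PE^\vee P^{-1}$. Equation \eqref{P1} becomes $E^\vee P^{-1}E=\tau^{-1}(1\oplus\beta^{-1})$. We may exchange $E$ and $E^\vee$ here: they agree on the isotypic component of $\one$, and every other summand has multiplicity one.
\end{proof}

\subsection{Three roots}\label{roots}
For a root $\alpha=w\alpha_1$, let $v_\alpha,\omega_\alpha,\Phi_\alpha,\dots$ be the translates of $v,\omega,\Phi,\dots$ by $w$. They do not depend on the choice of $w$, by Lemma \ref{nets}(2). Write $v_i=v_{\alpha_i}$.

Let $a,b$ be adjacent simple reflections, with roots $\alpha_a,\alpha_b$. Put
\[
A=v_{\alpha_a},\qquad B=v_{\alpha_b},\qquad C=v_{\alpha_a+\alpha_b},
\]
and write $\bar A,\bar B,\bar C$ for the objects of the opposite roots. There are two cycles of isomorphisms
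\[
AB\xrightarrow{\phi_1}CA\xrightarrow{\phi_2}BC\xrightarrow{\phi_3}AB,\qquad
BA\xrightarrow{\psi_1}CB\xrightarrow{\psi_2}AC\xrightarrow{\psi_3}BA .
\]
Here $\phi_1=c_{A,B}$, $\phi_2=(\omega_B^{-1}\otimes1)c_{C,A}$ and $\phi_3=c_{B,C}$, and the $\psi_i$ are defined in the same way with $A$ and $B$ exchanged.

The object $AB$ is simple, because $AA$ and $BB$ have only the summand $\one$ in common. So $\phi_3\phi_2\phi_1$ is a scalar $\lambda$. Applying $a$ to this equation gives
$c_{C,B}(\omega_C^{-1}\otimes1)c_{B,\bar A}c_{\bar A,C}=\lambda$. Composing with $\omega_A\otimes1$ and using naturality, we get $\psi_2\psi_1\psi_3=\lambda$. Thus both cycles give the same scalar, and by $W$-equivariance it is the same for all adjacent pairs. Define
\begin{align*}
\Gamma&=(1\otimes\phi_2)(\phi_3^{-1}\otimes1)(1\otimes\psi_3)\colon AAC\to BBC,\\
\Gamma'&=(1\otimes\psi_2)(\psi_3^{-1}\otimes1)(1\otimes\phi_3)\colon BBC\to AAC .
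\end{align*}

\begin{lemma}\label{three}
We have $\lambda^3=1$, and on $C\oplus AAC$,
\[
(\lambda^{-1}\oplus\Gamma')(E_B^{-1}\otimes1)(\lambda^{-1}\oplus\Gamma)(E_A^{-1}\otimes1)=\lambda .
\]
\end{lemma}

\begin{proof}
Naturality of $c_{-,C}$ and $c_{C,-}$ with respect to $\eta_A$, together with Lemma \ref{two}, gives
\[
(\phi_1\otimes1)(1\otimes\psi_3)(\eta_A\otimes1)=1\otimes\eta_A,\qquad
(1\otimes\phi_2)(\phi_2\otimes1)(1\otimes\eta_A)=\tau^{-1}\eta_B\otimes1 .
\]
Since $\phi_3^{-1}\phi_1^{-1}=\lambda^{-1}\phi_2$, it follows that
\begin{equation}\label{Geta}
\Gamma(\eta_A\otimes1)=(\lambda\tau)^{-1}\eta_B\otimes1 .
\end{equation}
The same holds for $\Gamma'$ with $A$ and $B$ exchanged.

We have $c_{A,\bar A}(1\otimes\omega_A)=\tau\beta_A$, so the Yang--Baxter equation on $ACB$ reads
\[
(\phi_3\otimes1)(1\otimes\phi_1)(\psi_3\otimes1)=\tau\,(1\otimes\psi_3)(\beta_A\otimes1)(1\otimes\psi_2).
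\]
Substituting $\phi_3\phi_2=\lambda\phi_1^{-1}$ in the middle of $\Gamma'\Gamma$, we obtain
\begin{equation}\label{GG}
\Gamma'\Gamma=\lambda\tau^{-1}\beta_A^{-1}\otimes1 .
\end{equation}
On $\eta_A\otimes1$ this says that $(\lambda\tau)^{-2}=\lambda\tau^{-2}$. So $\lambda^3=1$.

By \eqref{stab}, the summands $\alpha_a(g)C$ of $AAC$ are pairwise nonisomorphic, and $\alpha_a(g)C\cong\alpha_b(-g)C$. So $\Gamma$ maps the first of these onto the second. Put $\hat\Gamma=(\lambda\tau)^{-1}\oplus\Gamma$, and omit the factors $\otimes1$ from the notation. By \eqref{Geta} we have $E_B\hat\Gamma=\hat\Gamma E_A^\vee$. Also $\lambda^{-1}\oplus\Gamma=\hat\Gamma P$. By \eqref{GG} and Lemma \ref{two}, the product in the statement is
\[
(\lambda^{-1}\oplus\Gamma')\,\hat\Gamma\,(E_AP^{-1}E_A^\vee)^{-1}
=(\lambda^{-2}\tau^{-1}\oplus\lambda\tau^{-1}\beta_A^{-1})\cdot\tau(1\oplus\beta_A)=\lambda^{-2}\oplus\lambda=\lambda .\qedhere
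\]
\end{proof}

\section{Realizing the Hecke algebra}

Consider the Hecke algebra of $W$ over $\Z[\mathsf v]$, with quadratic relations $\mathsf T_i^2=1+\mathsf v\mathsf T_i$. Write $\mathsf T_x\mathsf T_y=\sum_zk^z_{x,y}(\mathsf v)\mathsf T_z$. The polynomials $k^z_{x,y}$ have nonnegative coefficients.

\begin{theorem}\label{hecke}
The category $\cG$ has a second product $*$, which makes it a fusion category $\cH$. For $X\in\cG_x$ and $Y\in\cG_y$,
\[
X*Y=\bigoplus_{z\in W}K^z_{x,y}\,XY ,
\]
where $K^z_{x,y}\in\cG_{z(xy)^{-1}}$ is obtained from $k^z_{x,y}$ by replacing each monomial $\mathsf v^r$ with a product of $r$ objects $v_\alpha$. The braided subcategory $\cG_1$ lifts to $\cZ(\cH)$. Its half-braidings are the maps $c_{\xi,-}$ of $\cG$, and the associators involving an object $\xi\in\cG_1$ are those induced by $c_{\xi,-}$.
\end{theorem}

We construct $\cH$ as a category of matrices that commute with the right multiplications by the $\mathsf T_k$. Fix a square root $\zeta$ of $\lambda$, so that $\zeta^6=1$. (For $p=2$ take $\zeta=1$.)

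\subsection{Matrices}
A \emph{matrix of type $w$} is a matrix $M$ indexed by $W\times W$, with entries $M_{y,x}\in\cG_{yx^{-1}w^{-1}}$. For $Y\in\cG$ let $D(Y)$ be the diagonal matrix with entries ${}^xY$. The crossed braiding gives an isomorphism $c\colon M\,{}^wD(Y)\to D(Y)M$.

Define $L_i$ of type $s_i$ and $R_k$ of type $1$ by the following nonzero entries:
\begin{align*}
(L_i)_{s_ix,x}&=\one,&(L_i)_{x,x}&=v_i\quad\text{if }s_ix<x,\\
(R_k)_{xs_k,x}&=\one,&(R_k)_{x,x}&=v_{-x\alpha_k}\quad\text{if }xs_k<x .
\end{align*}
On a pair $u<us_k$, the matrix $R_k$ is the matrix $L$ of the root $u\alpha_k$. So the maps $\Phi_{u\alpha_k}$ give an isomorphism $\mu_k\colon R_k^2\to1\oplus R_kD(v_k)$.

An object of the category $\cK$ is a matrix $M$ of some type $w$, together with isomorphisms $\iota_k\colon R_kM\to M\,{}^wR_k$ for all $k$, such that
\begin{equation}\label{compat}
(M\,{}^w\mu_k)(\iota_k\,{}^wR_k)(R_k\iota_k)=\bigl(1\oplus(\iota_k\,{}^wD(v_k))(R_kc^{-1})\bigr)(\mu_kM).
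\end{equation}
A morphism is an entrywise morphism, between matrices of the same type, that commutes with all the $\iota_k$. The product is $M\circ M'=M\,{}^wM'$, with the composite $\iota_k$. This makes $\cK$ monoidal.

For $X\in\cG_x$, let $M\tl X$ be the matrix $(M_{y,z}X)$, of type $x^{-1}w$, with the isomorphisms $(Mc^{-1})(\iota_kX)$. Naturality of $c$ and the hexagon equations show that it belongs to $\cK$, and that $c$ gives isomorphisms
\begin{equation}\label{prod}
(M\tl X)\circ(M'\tl X')\cong(M\circ M')\tl({}^wX'\,X).
\end{equation}
When $x=w$, the last factor is isomorphic to $XX'$ by $c$.

If $xs_k>x$, then $\iota_k$ identifies column $xs_k$ of a morphism with $R_k$ times column $x$. Therefore \emph{a morphism in $\cK$ is determined by its column at $1\in W$.}

\subsection{The generators}\label{gens}
We make $L_i$ into an object $T_i$ of $\cK$. Both $L_i$ and $R_k$ are block diagonal with respect to the double cosets $\langle s_i\rangle u\langle s_k\rangle$. We take $u$ of minimal length and define $\iota_k$ block by block.

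If the double coset has four elements, then $L_i=\diag(L,L)$ and
\begin{equation}\label{free}
R_k=\begin{pmatrix}0&1\\1&D(v_{u\alpha_k})\end{pmatrix},
\end{equation}
with $D$ restricted to $\langle s_i\rangle$. We let $\iota_k$ be $c^{-1}$ on the lower right block and the identity on the others.

If it has two elements, then $u\alpha_k=\alpha_i$, and $L_i$ and $R_k$ are both the matrix $L$ of the root $\alpha_i$. Let $e_k(u)$ be the number of $j\ne k,k+1$ whose order relative to $k$ is reversed by $u$. Let $\delta$ be the automorphism of $L$, or of $\bar L$, that multiplies the lower left entry by $\zeta^{e_k(u)}$ and the upper right entry by $\zeta^{-e_k(u)}$, and fixes the diagonal. We put
\[
\iota_k=(L\delta)\,\Phi_{\alpha_i}\,(\delta^{-1}L).
\]

These maps satisfy \eqref{compat}, and $\Phi_{\alpha_i}^{-1}$ defines an isomorphism in $\cK$,
\begin{equation}\label{quad}
T_i\circ T_i\cong1\oplus(T_i\tl v_i).
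\end{equation}
On a block of size four, the two assertions follow from the naturality and multiplicativity of $c$ in its second and first variable, respectively. On a block of size two with $\delta=1$ they are the two forms \eqref{pent} of the pentagon. Inserting $\delta$ preserves both, because $\delta$ is an automorphism of $R_k$ compatible with $\mu_k$.

\begin{lemma}\label{braid}
The objects $T_i$ satisfy the braid relations up to isomorphism in $\cK$.
\end{lemma}

\begin{proof}
Let $a\ne b$ be simple reflections, let $W'=\langle a,b\rangle$, and let $\Delta$ be its longest element. Let $T$ and $T'$ be the products of $T_a$ and $T_b$ along the two reduced words of $\Delta$. In steps 1--4 we consider only the rows and columns in $W'$, and only the $\iota_k$ with $s_k\in\{a,b\}$.

\medskip
1. \emph{Reduction to one column.} The columns of $T$ and $T'$ at $1$ both consist of a single $\one$ in row $\Delta$. Start with the identity map between them. Using the $\iota_k$ along a reduced word of $x$, we get an isomorphism $f_x$ between the columns at $x$. Only $\Delta$ has two reduced words. Suppose that they give the same $f_\Delta$. Then $f=(f_x)$ commutes with $\iota_k$ on column $x$ whenever $xs_k>x$. By \eqref{compat}, it also commutes on that column with the twofold iterate of $\iota_k$, and hence with $\iota_k$ on column $xs_k$. So it is enough to show that the two definitions of $f_\Delta$ agree.

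Let $R$ and $R'$ be the products of the $R_k$ along the two reduced words, the first letter acting first. The column at $1$ of the composite $\iota$ is an isomorphism $\iota(T,R)$ from column $\Delta$ of $R$ to column $\Delta$ of $T$, and similarly for the other three pairs. The two definitions agree exactly when
\begin{equation}\label{flat}
\iota(T,R')^{-1}\iota(T,R)=\iota(T',R')^{-1}\iota(T',R).
\end{equation}
Both sides can be computed one letter at a time. Let $\sigma_1$ be the identity between the columns of $R$ and $R'$ at $1$. Given a map $\sigma_x$ between their columns at $x$, and $s_ix>x$, put
\begin{equation}\label{prop}
\sigma_{s_ix}=\iota^{-1}\,(L_i\,{}^{s_i}\sigma_x)\,\iota .
\end{equation}
The two sides of \eqref{flat} are the two resulting values of $\sigma_\Delta$.

\medskip
2. \emph{Paths.} Column $x$ of a product of matrices $L_i$ and $R_k$ is a sum over paths starting at $x$. Each step raises the length, lowers it, or stays in place; we write these steps as $+$, $-$, $0$, from first to last. Each step $0$ contributes an object $v_\alpha$, and later steps contribute further to the left. The map $\iota_k$ turns a left step followed by a right step into a right step followed by a left step. By \ref{gens} it does so as follows, where $x$ is the starting point and $e$ is the value of $e_k$ on its double coset.
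\begin{enumerate}
\item[(i)] If $s_ix\ne xs_k$, each step keeps its kind. The map is $c^{-1}$ if both steps are $0$, and the identity otherwise.
\item[(ii)] If $s_ix=xs_k>x$, then $(+-)\mapsto\zeta^{2e}(+-)$ and $(+0)\mapsto\zeta^e(+0)$.
\item[(iii)] If $s_ix=xs_k<x$, the map is $\zeta^e\omega$ on $(0-)$, and it is $(\zeta^{-e}\oplus1)F(\zeta^{-e}\oplus1)$ on $(-+)\oplus(00)$.
\end{enumerate}

\medskip
3. \emph{Commuting reflections.} Here $e=0$, and case (iii) does not arise in \eqref{prop}. Each $\sigma_x$ just exchanges the two steps of a path. The only braiding that occurs is between $v_{\alpha_a}$ and $v_{\alpha_b}$, and it is the identity by Lemma \ref{nets}(3). So \eqref{flat} holds.

\medskip
4. \emph{Adjacent reflections.} Now $e=0$ on $\{1,a\}$ and $\{1,b\}$, and $e=1$ on $\{ab,\Delta\}$ and $\{ba,\Delta\}$. We use the notation of \ref{roots}. A right step $0$ contributes $A$ at $a$, $B$ at $b$, and $C$ at $ab$ or $ba$. At $\Delta$ it contributes $B$ for the letter $a$ and $A$ for the letter $b$. We apply \eqref{prop} along $1,a,ba,\Delta$, and rules (i)--(iii) give the following table.
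\[
\begin{array}{c|c|c|l}
&\text{path along }aba&\text{path along }bab&\text{map}\\ \hline
\sigma_a&(-++)&(++-)&\zeta^{-2}\\
&(0++)&(++0)&\zeta^{-1}\\ \hline
\sigma_{ba}&(--+)&(+--)&\zeta^{-4}\\
&(-0+)&(+0-)&\zeta^{-3}\\
&(0+-)&(+-0)&\zeta^{-1}\\
&(0+0)&(+00)&\zeta^{-1}\phi_3\\ \hline
\sigma_\Delta&(---)&(---)&\zeta^{-6}\\
&(--0)&(0--)&\zeta^{-5}\\
&(0--)&(--0)&\zeta^{-1}\\
&(00-)&(0-0)&\zeta^{-1}\phi_1\\
&(0-0)&(00-)&\zeta^{-1}\psi_3\psi_2\\
&(-0+)\oplus(000)&(-0+)\oplus(000)&Q
\end{array}
\]
The last map $Q\colon C\oplus BAB\to C\oplus ABA$ is
\[
Q=\zeta^{-1}\bigl(1\oplus(1\otimes\psi_3)\bigr)(E_A^{-1}\otimes1)\bigl(\zeta^{-2}\oplus(1\otimes\psi_2)(\psi_3^{-1}\otimes1)\bigr).
\]

Only the last two rows use rule (iii), and we give them in detail. First move the left step from the beginning of the path to the end. The paths $(0-0)$, $(-0+)$, $(000)$ from $\Delta$ become the paths $(0+0)$, $(-0+)$, $(0+0)$ from $ba$, followed by the left steps $-$, $+$, $0$. The three maps are $\zeta^2$, $1$ and $\zeta\psi_3^{-1}\otimes1$. Next, ${}^a\sigma_{ba}$ contributes $\zeta^{-1}c_{C,B}$, $\zeta^{-3}$ and $\zeta^{-1}(1\otimes c_{C,B})$. Now move the left step back. Rule (iii) contributes $\zeta^{-1}\omega_A^{-1}\otimes1$ on the first path, and $(\zeta\oplus1)F_A^{-1}(\zeta\oplus1)\otimes1$ on the sum of the other two. Finally, rules (i) and (ii) contribute $\zeta^{-1}\psi_3$, $\zeta^{-2}$ and $\zeta^{-1}(1\otimes\psi_3)$. The products are as stated.

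The definitions are symmetric in $a$ and $b$. So the inverse of the other value of $\sigma_\Delta$ is given by the same table with $a,A,\phi_i$ and $b,B,\psi_i$ exchanged; call its last entry $Q'$. Composing the two maps, we get $\zeta^{-12}$, $\zeta^{-6}$, $\zeta^{-6}$ on the first three rows of $\sigma_\Delta$, and $\zeta^{-2}\lambda$ on the next two. All of these equal 1. On the last row we get $Q'Q$, which is conjugate to
\[
\lambda^{-1}(\lambda^{-1}\oplus\Gamma')(E_B^{-1}\otimes1)(\lambda^{-1}\oplus\Gamma)(E_A^{-1}\otimes1).
\]
This is the identity by Lemma \ref{three}. So \eqref{flat} holds.

\medskip
5. \emph{The other cosets.} Let $u$ be of minimal length in $W'u$. The blocks of $T$ and $T'$ on $W'u$ are the same matrices as on $W'$, and we use the same isomorphism $f$ on each. Fix any $k$. By Deodhar's lemma, either $us_k$ is also minimal in its coset, or $us_k=s_lu$ with $s_l\in\{a,b\}$.

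In the first case we may assume that $u<us_k$. On $W'u\cup W'us_k$ the matrix $R_k$ has the form \eqref{free}, with $D$ restricted to $W'$. For both $T$ and $T'$ the map $\iota_k$ is the inverse crossed braiding, so $f$ commutes with it by naturality.

In the second case the block of $R_k$ on $W'u$ is the block of $R_l$ on $W'$. If $x\in W'$ and $x\alpha_l$ is simple, then $e_k(xu)=e_l(x)+e_k(u)$, because the lengths of $x$ and $u$ add. So $\iota_k$ on $W'u$ is obtained from $\iota_l$ on $W'$ by conjugating with a single automorphism of $R_l$, which multiplies each step $\pm$ by $\zeta^{\pm e_k(u)}$. (This conjugation does not change the maps in (i).) Hence $f$ commutes with $\iota_k$ here as well.
\end{proof}

\subsection{Proof of Theorem \ref{hecke}}
For each $w$ choose a reduced word, and let $T_w$ be the corresponding product of the $T_i$. For $X\in\cG_w$ the object $T_w\tl X$ has type 1, and its column at $1$ consists of $X$ in row $w$. Morphisms are determined by that column. So the functor $\cG\to\cK$ given on $\cG_w$ by $X\mapsto T_w\tl X$ is fully faithful. Let $\cH$ be its essential image. It is semisimple, has finitely many simple objects, and has a simple unit.

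By \eqref{prod}, \eqref{quad} and Lemma \ref{braid},
\[
T_i\circ T_w\cong\begin{cases}T_{s_iw}&\text{if }s_iw>w,\\ T_{s_iw}\oplus(T_w\tl v_i)&\text{if }s_iw<w.\end{cases}
\]
By induction $T_x\circ T_y\cong\bigoplus_zT_z\tl K^z_{x,y}$, with $K^z_{x,y}$ as stated. So $\cH$ is closed under products, and \eqref{prod} gives the formula for $*$. For $\xi\in\cG_1$, applying $c_{\xi,-}$ entrywise gives a half-braiding on $\cH$. By naturality it commutes with all the isomorphisms just used, which gives the assertions about $\cG_1$.

It remains to check rigidity. The subcategory $\cG_1\oplus\cG_{s_i}$ of $\cH$ has product and associator given by $v_i$ and $\Phi_{\alpha_i}$, as one sees on the column at $1$. It is therefore equivalent to $\cC'\boxtimes\cA^{\boxtimes(p-2)}$, and its objects have duals. Every simple object of $\cH$ is a summand of a product of such objects, so it has duals too.\qed

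\section{Proof of Theorem \ref{main}}

By Theorem \ref{RW} and \ref{notation}, it is enough to show that $|G[p]|\le p^2$ for each prime $p$ dividing $n$. Fix such a prime and an element $t\in G$ of order $p$. Let $\kappa=s_1\cdots s_{p-1}$, a cycle of length $p$.

\subsection{A subcategory}
Let $\cG^0\subset\cG$ be the fusion subcategory generated by the $v_\alpha$. We claim that the simple objects of $\cG^0_1$ form the group
\[
N_0=\{\xi\in N:\textstyle\sum_j\xi_j=0\}.
\]
They include $N_0$, because $v_\alpha v_\alpha$ contains every $\alpha(g)$. Conversely, $\bg$ is fixed by $W$, so $c_{Y,\bg}c_{\bg,Y}$ is a scalar for simple $Y$. This scalar is multiplicative and $W$-invariant, and $v$ is self-dual, so it takes the same value $\pm1$ on all the $v_\alpha$. A product of $v_\alpha$ that lies in $\cG_1$ has an even number of factors. Hence every $\xi\in\cG_1^0$ satisfies $\ip g{\sum_j\xi_j}=1$ for all $g$, which proves the claim.

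By Theorem \ref{hecke}, $\cG^0$ is also closed under $*$. Let $\cX$ be the resulting fusion subcategory of $\cH$. The group $N_0$ acts transitively on the simple objects of $\cG^0_y$, with stabilizer $H_y$. Since $H_\kappa=N_0$, the component $\cG^0_\kappa$ has a single simple object $X$. Its dimension in $\cG$ is $n^{(p-1)/2}$.

The objects of $N_0$ lie in $\cZ(\cX)$, and their double braiding is $\ip\cdot\cdot$. The radical of this form on $N_0$ is
\[
S=\{\bs:s\in G[p]\}.
\]
Double braiding gives a natural action of $N_0$ on every object of $\cZ(\cX)$, and hence on the spaces \eqref{tube} for $\cX$. With a suitable choice of orientation, $\nu\in N_0$ sends $f\colon U*Y\to Y*U'$ to
\[
u_\nu f=(1\otimes f)(c_{\nu,U}^{-1}\otimes1)\colon U*\nu Y\to\nu Y*U'.
\]
We write a subscript $\chi$ for the part on which $N_0$ acts by a character $\chi$.

In the sums below $Y$ runs over simple objects. For $\xi\in N_0$, equation \eqref{Xi} gives an isomorphism of $N_0$-modules
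\begin{equation}\label{ind}
\bigoplus_{Y\in\cG_y^0}\Hom(\xi Y,Y)\cong
\begin{cases}\Ind_{H_y}^{N_0}\,\Xi_y(\cdot,\xi)^{-1}&\text{if }\xi\in H_y,\\0&\text{otherwise.}\end{cases}
\end{equation}
We will use the character
\[
\chi(\nu)=\ip t{\textstyle\sum_jj\,\nu_j}.
\]

\begin{lemma}\label{lower}
There are $|N_0|/p$ nonisomorphic simple objects of $\cZ(\cX)$ that are fixed by tensoring with $\bt$, occur exactly once in $I(X)$, and on which $S$ acts by $\chi|_S$.
\end{lemma}

\begin{proof}
Let $Z=I(\one)_\chi$. For $\bs\in S$ we have $\bs Z=I(\bs)_\chi$, so $\Hom(\bs Z,Z)$ is the $\chi$-part of the sum over $y$ of \eqref{ind}, with $\xi=\bs$. Suppose that $\bs\in H_y$. Since $\Xi_y(\nu,\bs)\Xi_y(\bs,\nu)=\ip\nu\bs=1$, formula \eqref{stab} gives, for all $\xi\in N$,
\[
\Xi_y(\xi-y\xi,\bs)^{-1}=\prod_j\ip s{\xi_j},\qquad\text{while}\qquad
\chi(\xi-y\xi)=\prod_j\ip{(j-y(j))t}{\xi_j}.
\]
So $y$ contributes one dimension if $(j-y(j))t=s$ for all $j$, and nothing otherwise. If $s\notin\langle t\rangle$ there is no such $y$. If $s\in\langle t\rangle$ there is exactly one; it is a power of $\kappa$, and $\bs\in H_y$.

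Taking $s=0$ shows that $Z$ is simple. An element of $N_0$ that fixes $Z$ must preserve its character, and so lies in $S$. Hence the stabilizer of $Z$ is $\langle\bt\rangle$, and its orbit under $N_0$ has $|N_0|/p$ elements. They are all fixed by $\bt$, and $S$ acts on them by $\chi|_S$. Since $N_0$ fixes $X$, they all have the same multiplicity in $I(X)$.

This multiplicity is the dimension of the $\chi$-part of
\[
\Hom(I(X),I(\one))=\bigoplus_y\bigoplus_{Y\in\cG_y^0}\Hom(K^y_{\kappa,y}XY,Y).
\]
No nonempty subword of $s_1\cdots s_{p-1}$ has product 1. So $k^y_{\kappa,y}=0$ unless $y$ is the longest element $w_0$, in which case it is $\mathsf v^{p-1}$. The object $K^{w_0}_{\kappa,w_0}X$ lies in $\cG_1^0$, is fixed by $N_0$, and has dimension $n^{p-1}=|N_0|$. It is therefore $\bigoplus_{\xi\in N_0}\xi$. By \eqref{ind} and the nondegeneracy of $\Xi_{w_0}$, the space above is the regular representation of $N_0$. So the multiplicity is one.
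\end{proof}

\begin{lemma}\label{upper}
There are at most $p|N_0|/|S|$ simple objects with the properties listed in Lemma \ref{lower}.
\end{lemma}

\begin{proof}
An isomorphism $l\colon\bt X\to X$ gives $\bt I(X)\cong I(X)$, and hence an algebra automorphism $\theta$ of $\End(I(X))$ with $\theta^p=1$. In terms of \eqref{tube},
\[
\theta f=(1\otimes l)(c_{\bt,Y}\otimes1)(1\otimes f)(l^{-1}\otimes1)\qquad(f\colon X*Y\to Y*X).
\]
It commutes with the projection $\pi=|S|^{-1}\sum_{\bs\in S}\chi(\bs)^{-1}u_{\bs}$.

The image of $\pi$ is a sum of matrix algebras, one for each simple summand of $I(X)$ on which $S$ acts by $\chi|_S$. The map $\theta$ permutes them as $\bt$ permutes the summands. On a fixed matrix algebra it is conjugation by a matrix $M$ of finite order, so its trace there is $|\tr M|^2\ge0$. On a fixed algebra of dimension one its trace is 1. The number we want is therefore at most $\tr(\theta\pi)$.

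We compute this trace from the decomposition
\[
\End(I(X))=\bigoplus_{y,z\in W}V_{y,z},\qquad
V_{y,z}=\bigoplus_{Y\in\cG_y^0}\Hom\bigl(K^z_{\kappa,y}XY,\ K^z_{y,\kappa}YX\bigr),
\]
which is preserved by $\theta$ and by the $u_{\bs}$. If $V_{y,z}\ne0$, then $zy^{-1}$ and $y^{-1}z$ are both products of subwords of $s_1\cdots s_{p-1}$.

Suppose first that $zy^{-1}\ne\kappa$. Then $zy^{-1}$ has a cycle of length less than $p$. The coordinates of $\bt$ have nonzero sum over this cycle, so $\bt\notin H_{zy^{-1}}$. Thus $\bt$ fixes no simple object of $\cG_{zy^{-1}}$. Decompose $V_{y,z}$ according to the isotypic components of the object $K^z_{\kappa,y}X\in\cG_{zy^{-1}}$. The $u_{\bs}$ preserve each of the resulting summands, and $\theta$ permutes them without fixed points. So $\theta\pi$ has trace zero on $V_{y,z}$.

Suppose now that $z=\kappa y$ and $V_{y,z}\neq0$. Then $y^{-1}z$ is a cycle of length $p$ and the product of a subword, so it equals $\kappa$. Hence $y$ commutes with $\kappa$ and is one of its $p$ powers. Both coefficient objects are $\one$, so
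\[
V_{y,\kappa y}=\bigoplus_{Y\in\cG^0_y}\Hom(XY,YX),
\]
with the products taken in $\cG$. By the last sentence of Theorem \ref{hecke}, this is, as an $N_0$-module, the part of degree $y$ of the algebra $\End(I(X))$ formed for $\cG^0$ instead of $\cX$. That algebra is graded by $\langle\kappa\rangle$, and its part of trivial degree is $\C[N_0]$. It contains the ribbon twist, which is invertible of degree $\kappa^{\pm1}$. So each $V_{y,\kappa y}$ is a regular representation of $N_0$.

It follows that $\pi V_{y,\kappa y}$ has dimension $|N_0|/|S|$. Since $\theta$ has finite order, its trace on this space has absolute value at most $|N_0|/|S|$. Summing over the $p$ values of $y$ proves the lemma.
\end{proof}

\subsection{Conclusion}
Lemmas \ref{lower} and \ref{upper} give
\[
\frac{|N_0|}p\le\frac{p\,|N_0|}{|G[p]|}.
\]
So $|G[p]|\le p^2$ for every prime $p$, and $G$ is generated by two elements.\qed

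\section{An example}

For $p=2$ the category $\cX$ is $\cC$ itself, $X=\rho$, and no braid relation is needed. The objects of Lemma \ref{lower} are the central objects
\[
g\oplus(g+t)\oplus\rho ,
\]
familiar in the unitary case from \cite{I1}. There are $n/2$ of them. The algebra $\End(I(\rho))$ has dimension $n^2+2n$. The part of dimension $n^2$ contributes nothing to the trace, and the rest contributes at most $2n/|G[2]|$. For $G=\Z/2\times\Z/2\times\Z/4$ we would have eight objects and room for four.

For odd $p$, translation by $t$ fixes no object $g\oplus h\oplus\rho$, and this is why we pass to $S_p$. For $G=(\Z/3)^3$ the category built from $S_3$ would have 243 objects as in Lemma \ref{lower}, and room for 81. When $|G[p]|=p^2$, which occurs by Theorem \ref{RW}, the two lemmas give the same number. So neither estimate can be improved in general.

\section{The ground field}

A fusion category over an algebraically closed field of characteristic zero is defined over a finitely generated subfield, and this subfield embeds in $\C$. The categories of Theorem \ref{RW} are defined over the algebraic numbers. So Theorem \ref{main} holds over every algebraically closed field of characteristic zero.

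In positive characteristic, a fusion category of nonzero global dimension lifts to characteristic zero with the same fusion rules \cite[Section 9]{ENO1}. The restriction to two generators therefore holds for these categories too. Our argument does not cover categories of global dimension zero.

\end{document}
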